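# Logarithmic sensitivity prevents blow-up in the planar Keller–Segel and Keller–Segel–Navier–Stokes systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fully parabolic Keller–Segel system with sensitivity $\chi/c$ in a smooth bounded planar domain has global, uniformly bounded classical solutions for every $\chi>0$, with or without coupling to the Navier–Stokes equations. No smallness, symmetry or convexity is assumed. More generally, if a possibly matrix-valued sensitivity tends to a scalar $\sigma\ge0$ at large signal concentrations, then solutions of mass $m$ are bounded whenever $\sigma m<4\pi$. This constant is sharp. The main step is a regularity criterion: in two dimensions, a bounded signal forces a bounded cell density. The criterion also yields large-data classical solutions of the chemotaxis–consumption system with rotational flux.

## 1. Introduction

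Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain, $\tau>0$, $\kappa\in\{0,1\}$ and $\Phi\in C^2(\overline\Omega)$. Consider

$$
\begin{aligned}
n_t+u\cdot\nabla n&=\nabla\cdot\big(\nabla n-nS(x,n,c)\nabla c\big),\\
\tau(c_t+u\cdot\nabla c)&=\Delta c-c+n,\\
u_t+\kappa(u\cdot\nabla)u&=\Delta u+\nabla P+n\nabla\Phi,\qquad \nabla\cdot u=0,
\end{aligned}\tag{1.1}
$$

with $(\nabla n-nS\nabla c)\cdot\nu=\partial_\nu c=0$ and $u=0$ on $\partial\Omega$. Writing $A$ for the Stokes operator, we assume throughout that

$$
0\le n_0\in C(\overline\Omega),\quad m:=\int_\Omega n_0>0,\quad c_0\in W^{1,\infty}(\Omega),\quad \inf c_0>0,\quad u_0\in D(A^\alpha)
$$

for some $\alpha\in(\frac12,1)$. The choice $\Phi=0$, $u_0=0$ gives the fluid-free system.

### Previous results

The central example is the Weber–Fechner sensitivity $S=\chi/c$. It has been a long-standing question whether planar solutions can blow up when $\chi$ is large.

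* **Without fluid, $\tau=1$.** Global existence for $\chi\le1$, and for radial solutions with $\chi<5/2$, goes back to Biler [2] and Nagai, Senba and Yoshida [22]; see also Winkler [24]. Fujie [8] proved boundedness for $\chi<1$. In convex domains, Lankeit [15] reached $\chi<1.015$, and Ahn, Kang and Lee [1] reached $\chi<2$. See [17] for a recent account.
* **Without fluid, arbitrary $\chi$.** Fujie and Senba treated the parabolic–elliptic system [9], radial solutions with small $\tau$ [10], and convex domains with a small time constant in the first equation [11]. For the general problem, Lankeit and Winkler [16] constructed generalized solutions.
* **With fluid.** Black, Lankeit and Mizukami obtained global classical solutions for $\chi<1$, leaving boundedness open [3]. For larger $\chi$ and Stokes flow they constructed generalized solutions [4], which exclude persistent Dirac masses but not blow-up. Matrix-valued sensitivities have recently been studied for a parabolic–elliptic model in [29]; see also [27].

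### Results

We call a global solution *bounded* if

$$\sup_{t>0}\big(\|n(t)\|_\infty+\|c(t)\|_{W^{1,\infty}}+\|A^\alpha u(t)\|_2\big)<\infty .$$

**Theorem A.** *Let $S=\chi/c$. For every $\chi>0$ and $\tau>0$, the maximal classical solution of (1.1) is global and bounded, and $\inf_{\Omega\times(0,\infty)}c>0$.*

In fact, only the limit of the sensitivity as $c\to\infty$ matters.

**Theorem B.** *Let $S\in C^2(\overline\Omega\times[0,\infty)\times(0,\infty);\mathbb R^{2\times2})$ satisfy*

$$|S(x,n,c)-\sigma\,\mathrm{Id}|\le\omega(c),$$

*where $\sigma\ge0$ and $\omega:(0,\infty)\to[0,\infty)$ is nonincreasing with $\omega(c)\to0$ as $c\to\infty$. If $\sigma m<4\pi$, then (1.1) has a global bounded classical solution with $\inf c>0$. In particular, there is no restriction on the mass if $\sigma=0$.*

The constant is sharp. For $S\equiv\sigma>0$ and no fluid, there are unbounded solutions with $\sigma m$ arbitrarily close to $4\pi$ [13].

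No novelty is claimed for constant $S$. In that case the fluid-free result is due to Nagai, Senba and Yoshida [21]. With fluid, Winkler [26] constructed generalized solutions for $\sigma m<2\pi$, and the optimal threshold is the subject of [28].

**Theorem C.** *Replace the second equation of (1.1) by $\tau(c_t+u\cdot\nabla c)=\Delta c-nc$. Let $S\in C^2(\overline\Omega\times[0,\infty)^2;\mathbb R^{2\times2})$ satisfy $|S(x,n,c)|\le S_0(c)$ with $S_0$ nondecreasing. Then there is a global bounded classical solution for all initial data as above.*

For such general $S$, classical solutions were to our knowledge known only under smallness conditions [5, 18], even without fluid. For large data, generalized solutions were known to exist and to become smooth eventually [12, 25].

Nothing is claimed here in dimensions three and higher.

### The idea

For large $\chi$ no coercive Lyapunov functional is known, and we do not look for one. We use the functionals $\int\log(1+kn)$ at all scales $k$.

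Suppose the signal is bounded, and fix a time $T$. These functionals show that at some time in $[T-h,T]$ the density is spread out at length scale $\sqrt h$. They also show that if it is not small at that scale, then a definite amount of mass still has density of order $1/h$ at time $T$. Since the total mass is finite, this can happen for only boundedly many dyadic $h$. At any other scale a small-data estimate applies.

The signal itself is bounded by a separate stopping-time argument.

The functional $\int\log(1+n)$ and its combination with Trudinger's inequality come from the theory of generalized solutions [12, 25, 26]. Its localization is in the spirit of the logarithmic estimates of Nash and Moser.

## 2. Two a priori estimates

We will reduce all three theorems to the system

$$
n_t=\nabla\cdot(\nabla n-nb),\qquad \tau v_t=\Delta v-v+f\qquad\text{in }\Omega\times(0,T_*),\tag{2.1}
$$

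with $(\nabla n-nb)\cdot\nu=\partial_\nu v=0$ on $\partial\Omega$. Here $T_*\le\infty$, the functions $n\ge0$ and $v$ belong to $C(\overline\Omega\times[0,T_*))\cap C^{2,1}(\overline\Omega\times(0,T_*))$, and $b\in C^{1,0}(\overline\Omega\times(0,T_*))$. We assume that, for a constant $\Lambda$ and a function $a\ge0$,

$$
\begin{gathered}
\|n(0)\|_\infty+\|v(0)\|_{W^{1,\infty}}\le\Lambda,\qquad |f|\le\Lambda(1+n),\\
|b|\le\Lambda|\nabla v|+a,\qquad \sup_t\|a(t)\|_4\le\Lambda .
\end{gathered}\tag{H}
$$

The mass $m=\int_\Omega n$ is conserved, so $\|f(t)\|_1$ is bounded.

**Proposition 1.** *If (H) holds and $|v|\le K$, then $n\le C(\Omega,\tau,\Lambda,K)$.*

**Proposition 2.** *Suppose that (H) holds, $f=n$, $v\ge0$, and*

$$|b-\sigma\nabla v|\le\omega_1(v)|\nabla v|+a,$$

*where $\sigma\ge0$, $\sigma m<4\pi$, and $\omega_1$ is nonincreasing and tends to zero at infinity. Then $v\le C(\Omega,\tau,\Lambda,\sigma,m,\omega_1)$.*

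Constants $C$ in the proofs depend only on the listed quantities. In particular they do not depend on $T_*$.

### Linear estimates

Let $\mathcal L=(\Delta-1)/\tau$ with Neumann conditions. The kernel $G(t,x,y)\ge0$ of $e^{t\mathcal L}$ satisfies the classical bounds [6]

$$G+t^{1/2}|\nabla_xG|+t|\partial_tG|\le Ct^{-1}e^{-\gamma t-\gamma|x-y|^2/t}\tag{2.2}$$

for some $\gamma>0$. Also, $e^{t\mathcal L}$ is uniformly bounded on $W^{1,4}(\Omega)$.

For $0\le s\le t$, define the part of the signal produced before time $s$ by

$$V_s(t):=e^{(t-s)\mathcal L}v(s)=e^{t\mathcal L}v(0)+\frac1\tau\int_0^se^{(t-r)\mathcal L}f(r)\,dr .$$

By (2.2), we have $\|\nabla e^{t\mathcal L}\|_{L^1\to L^q}\le Ct^{-3/2+1/q}e^{-\gamma t}$, with analogous bounds for $e^{t\mathcal L}$ and $\partial_te^{t\mathcal L}$. Integrating these in time, and using only the bounds on $v(0)$ and $\|f\|_1$, we obtain

$$\|v(t)\|_2+\|\nabla v(t)\|_p\le C_p\qquad(1\le p<2).\tag{2.3}$$

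In the same way, for $0<t-s\le1$,

$$\|\nabla V_s(t)\|_4\le C(t-s)^{-1/4},\qquad \|\nabla(v-V_s)(t)\|_{4/3}\le C(t-s)^{1/4},\tag{2.4}$$

$$\|\nabla V_s(t)\|_\infty\le C(t-s)^{-1/2},\qquad \|\partial_tV_s(t)\|_\infty\le C(t-s)^{-1}.\tag{2.5}$$

### Sobolev inequalities

Let $D=\mathbb R^2$, or $D=h^{-1/2}\Omega$ with $0<h\le1$. With constants independent of $h$,

$$\|g\|_q\le C\sqrt q\,\|g\|_{H^1(D)}\qquad(2\le q<\infty),\tag{2.6}$$

$$\|g\|_4^4\le C\|g\|_{H^1(D)}^2\,\sup_{x\in\mathbb R^2}\int_{D\cap B_1(x)}g^2 .\tag{2.7}$$

Indeed, rescaling one extension operator for $\Omega$ gives extension operators for $h^{-1/2}\Omega$ that are uniformly bounded on both $L^2$ and $H^1$. Hence Trudinger's inequality (2.6) and Ladyzhenskaya's inequality $\|g\|_4^4\le C\|g\|_2^2\|g\|_{H^1}^2$ hold uniformly. To get (2.7), apply the latter to $\varphi_ig$ and sum, where the $\varphi_i$ are lattice translates of a cutoff supported in $B_1$ with $\sum_i\varphi_i^4\ge1$.

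## 3. A bounded signal forces a bounded density

We prove Proposition 1.

### Step 1. A small-data estimate

*For each $C_1$ there is $\varepsilon>0$ with the following property. Let $0\le s\le t_1\le T<T_*$, $T-t_1\le h\le1$, and $z=v-V_s$. If*

$$\|\nabla z(t_1)\|_2^2+\int_{t_1}^T\|\nabla V_s\|_4^4\le C_1\quad\text{and}\quad h\|n(t_1)\|_2^2\le\varepsilon,\tag{3.1}$$

*then $h\|n(T)\|_2^2\le1$.*

Suppose that $h\|n\|_2^2\le1$ on $[t_1,t]$ for some $t\le T$. Testing $\tau z_t=\Delta z-z+f$ with $-\Delta z$ gives

$$\tau\frac d{dt}\|\nabla z\|_2^2+\|\Delta z\|_2^2\le\|f\|_2^2\le C/h .$$

Since $\|\nabla z\|_4^4\le C\|\nabla z\|_2^2\|\Delta z\|_2^2$, it follows from (H) and (3.1) that $\int_{t_1}^t\|b\|_4^4$ is bounded in terms of $C_1$. By Ladyzhenskaya's inequality,

$$\frac d{dt}\|n\|_2^2\le-\|\nabla n\|_2^2+\|b\|_4^2\|n\|_4^2\le C(1+\|b\|_4^4)\|n\|_2^2 .$$

Thus $h\|n(t)\|_2^2\le C_2\varepsilon$, with $C_2\ge1$ depending on $C_1$. Taking $\varepsilon=1/(2C_2)$ proves the claim by continuity.

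Applying the claim with $s=t_1=0$, we find $h_0\in(0,1]$, depending only on the data, such that $\|n(T)\|_2^2\le1/h_0$ for $T\le h_0$.

From now on, fix $T\in(h_0,T_*)$. For $0<h\le h_0$, put

$$I=[T-h,T],\qquad V=V_{T-h},\qquad z=v-V.$$

The constants in Steps 2–5 are independent of $T$, of $h$, and of the parameters $k$ and $L$ introduced below.

### Step 2. The drift on sets of area $O(h)$

We have $|z|\le2K$ and $z(T-h)=0$. Testing the equation for $z$ with $z$ gives

$$\int_I\|\nabla z\|_2^2\le\int_I\int_\Omega fz\le Ch.\tag{3.2}$$

Let $\theta:\Omega\times I\to[0,1]$ satisfy $\int_\Omega\theta(t)\le(m+4\pi)h$ for all $t\in I$. Then $\|\theta(t)\|_4^2\le C\sqrt h$. By (H), (3.2) and (2.4),

$$\int_I\int_\Omega\theta^2|b|^2\le Ch+C\sqrt h\int_I\big(\|\nabla V\|_4^2+\|a\|_4^2\big)\le Ch.\tag{3.3}$$

### Step 3. Two logarithmic estimates

For $k>0$, set $g_k=\log(1+kn)$ and $\theta_k=kn/(1+kn)$. For any Lipschitz function $\varphi(x)$, integration by parts gives

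$$
\begin{aligned}
\frac d{dt}\int_\Omega\varphi^2g_k
&=\int_\Omega(\varphi\nabla g_k-2\nabla\varphi)\cdot(\varphi\nabla g_k-\varphi\theta_kb)\\
&\ge\frac12\int_\Omega\varphi^2|\nabla g_k|^2-2\int_\Omega|\nabla\varphi|^2-\frac12\int_\Omega\varphi^2\theta_k^2|b|^2 .
\end{aligned}\tag{3.4}
$$

Here we used the identity $2(p-q)\cdot(p-r)=|p|^2-|q|^2-|r|^2+|p-q-r|^2$.

First take $\varphi=1$ and $k=h$. Both $g_h$ and $\theta_h$ lie between $0$ and $hn$. So (3.3) and (3.4) give $\int_I\|\nabla g_h\|_2^2\le Ch$. Together with (3.2), this provides a time $t_1\in[T-h/2,T]$ such that

$$\|\nabla g_h(t_1)\|_2^2+\|\nabla z(t_1)\|_2^2\le C.\tag{3.5}$$

By (2.4), $\|\nabla V\|_4^4\le C/h$ on $[t_1,T]$. Hence the first condition in (3.1) holds with a fixed $C_1$. Let $\varepsilon$ be the corresponding constant from Step 1.

Next take a cutoff $0\le\varphi\le1$ that equals $1$ on $B_{\sqrt h}(x)$, vanishes outside $B_{2\sqrt h}(x)$, and satisfies $|\nabla\varphi|\le h^{-1/2}$. Then (3.3) applies to $\theta=\varphi\theta_k$ for *every* $k>0$. Integrating (3.4) over $[t_1,T]$ gives

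$$\int_{\Omega\cap B_{\sqrt h}(x)}\log(1+kn(t_1))\le\int_{\Omega\cap B_{2\sqrt h}(x)}\log(1+kn(T))+Ch\tag{3.6}$$

for all $x\in\mathbb R^2$ and $k>0$.

### Step 4. Choice of the scale

Let $L\ge3$ and $h_j=2^{-j}h_0$. Using $\log(1+r)\le\sqrt r$ and summing a geometric series,

$$
\sum_{j\ge0}\frac1{h_j}\int_{\{Lh_jn(T)>1\}}\log(1+Lh_jn(T))
\le\int_\Omega\sqrt{Ln(T)}\sum_{j:\,Lh_jn(T)>1}h_j^{-1/2}\le4Lm .
$$

Therefore some term on the left with index $j\le4Lm$ is at most $1$. Fix $h=h_j$ for this index, so that

$$2^{-4Lm}h_0\le h\le h_0.\tag{3.7}$$

Where $Lhn(T)\le1$, we have $\log(1+Lhn(T))\le\log2$. So for $k=Lh$, the integral on the right of (3.6) is at most $(1+4\pi\log2)h$. We conclude that

$$\sup_x\int_{\Omega\cap B_{\sqrt h}(x)}\log(1+Lhn(t_1))\le Ch,\tag{3.8}$$

with $C$ independent of $L$.

### Step 5. Smallness at time $t_1$

On $D=h^{-1/2}\Omega$, define $\rho(x)=h\,n(\sqrt h\,x,t_1)$ and $g=\log(1+\rho)$. Then $\int_Dg^2\le\int_D\rho=m$, so (3.5) gives $\|g\|_{H^1(D)}\le C$. By (2.6),

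$$\|\rho\|_3=\|e^g-1\|_3\le\sum_{i\ge1}\frac{\|g\|_{3i}^i}{i!}\le\sum_{i\ge1}\frac{(C\sqrt i)^i}{i!}\le C.\tag{3.9}$$

By (3.8), the set $\{\rho>L^{-1/2}\}$ has measure at most $C/\log L$ in each unit ball. Hence

$$\int_{D\cap B_1(x)}g^2\le\frac\pi L+C(\log L)^{-1/2}\|g\|_4^2\le C(\log L)^{-1/2}.$$

Now (2.7) yields $\|g\|_4\le C(\log L)^{-1/8}$. Since $\rho\le(1+\rho)g$, the mass bound and (3.9) imply

$$h\|n(t_1)\|_2^2=\int_D\rho^2\le\|g\|_4\|\rho+\rho^2\|_{4/3}\le C(\log L)^{-1/8}.$$

Choose $L$, independently of $T$, so that the right side is at most $\varepsilon$. Step 1 and (3.7) give

$$\|n(T)\|_2^2\le2^{4Lm}/h_0 .$$

### Step 6. The uniform bound

We now know that $\sup_t\|f(t)\|_2\le C$. By (2.2), $\nabla v$ is bounded in $L^4$, and hence so is $b$. Apply Duhamel's formula to the first equation of (2.1) on $[(t-1)_+,t]$. The gradient bound for the Neumann heat kernel gives

$$\|n(t)\|_\infty\le C+C\int_{(t-1)_+}^t(t-r)^{-5/6}\|nb(r)\|_3\,dr\le C+C\sup_{r\le t}\|n(r)\|_\infty^{11/12}.$$

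This bounds $n$ and proves Proposition 1. ∎

## 4. The signal is bounded

We prove Proposition 2. When $\sigma>0$ we need the following Liouville theorem, which is proved in Section 6. It is not needed for Theorems A and C.

**Lemma 3.** *Let $N\ge0$ be bounded and continuous on $\mathbb R^2\times(-\infty,0]$, with $\sup_t\int N(t)<8\pi$. Suppose that, in distributions,*

$$N_t=\Delta N-\nabla\cdot(NE[N]),\qquad E[N](t):=\int_0^\infty\nabla e^{s\Delta}N(t-\tau s)\,ds .$$

*Then $N=0$.*

Write $Q_R(x,t)=(\overline\Omega\cap\overline{B_R(x)})\times[t-R^2,t]$. We only use cylinders with $R\le1$ and $R^2<t<T_*$.

If $n\le C'R^{-2}$ on $Q_R(x,t)$, and $s\ge0$ satisfies $0<t-s\le16R^2$, then

$$|(v-V_s)(x,t)|+R|\nabla(v-V_s)(x,t)|\le C(C'+m).\tag{4.1}$$

To see this, split the Duhamel integral for $v-V_s$. Inside $Q_R(x,t)$, use the pointwise bound on $n$. Outside it, use the mass bound and the estimate $G+R|\nabla_xG|\le CR^{-2}$, which follows from (2.2).

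The next lemma says that the density is controlled wherever the signal is large.

**Lemma 4.** *There are $K_0$ and $C_0$, depending only on the quantities listed in Proposition 2, such that*

$$v\ge K_0\ \text{ on }Q_R(x,t)\quad\Longrightarrow\quad n(x,t)\le C_0R^{-2}.$$

*Proof.* Otherwise there are solutions with the same structural constants, and cylinders $Q_{R_j}(x_j,t_j)$ on which $v\ge j$, such that $R_j^2n(x_j,t_j)\to\infty$. We suppress the dependence of the solution on $j$.

*Point selection.* We use the standard doubling argument; compare [23]. Let

$$\delta_j(x,t)=R_j-\max\{|x-x_j|,\sqrt{t_j-t}\},$$

and let $(y_j,s_j)$ maximize $\delta_j^2n$ over the cylinder. Put $d_j=\delta_j(y_j,s_j)$ and $\lambda_j=n(y_j,s_j)^{-1/2}$. Then $d_j/\lambda_j\to\infty$, and so $\lambda_j\to0$. Since $\delta_j\ge d_j/2$ on $Q_{d_j/2}(y_j,s_j)$, we have

$$n\le4\lambda_j^{-2}\quad\text{and}\quad v\ge j\qquad\text{on }Q_{d_j/2}(y_j,s_j).$$

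*Rescaling.* On $\Omega_j=\lambda_j^{-1}(\Omega-y_j)$, define

$$(n_j,v_j,b_j,a_j)(x,t)=(\lambda_j^2n,\ v,\ \lambda_jb,\ \lambda_ja)(y_j+\lambda_jx,\ s_j+\lambda_j^2t).$$

These functions satisfy the no-flux conditions and

$$\partial_tn_j=\nabla\cdot(\nabla n_j-n_jb_j),\qquad \tau\partial_tv_j=\Delta v_j-\lambda_j^2v_j+n_j .$$

Moreover, $n_j(0,0)=1$ and $\int n_j=m$. Along a subsequence, $\Omega_j$ converges locally smoothly to a set $\mathbb H$, which is either the plane or a half-plane.

On each bounded space-time set with $t\le0$, we eventually have $n_j\le4$. There we also have $|\nabla v_j|\le C$, with $C$ independent of the set. This follows from (2.5) and (4.1), with $R=\lambda_j$ and $t-s=\lambda_j^2$. The same splitting and (2.4) show that $\nabla v_j(t)$ is uniformly bounded in $L^4(\Omega_j)+L^{4/3}(\Omega_j)$.

By (H) and (2.3),

$$\|a_j(t)\|_4\le C\lambda_j^{1/2},\qquad \|\lambda_j^2v_j(t)\|_2\le C\lambda_j .$$

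Since $\omega_1(j)\to0$, it follows that $b_j-\sigma\nabla v_j\to0$ locally in $L^\infty_tL^4_x$.

*Passage to the limit.* The flux $n_jb_j$ is locally bounded in $L^\infty_tL^4_x$, and $4$ exceeds the dimension. Hence the $n_j$ are locally equi-Hölder, up to the boundary and up to $t=0$. This is [14, Chapter III, Theorem 10.1], applied near the boundary after flattening and reflection. The local energy inequality bounds $\nabla n_j$ in $L^2_{\rm loc}$.

Fix $\zeta\in C_c^\infty(\mathbb H)$ with $\int\zeta=1$. The equation for $v_j$ bounds $\frac d{dt}\int\zeta v_j$. Together with the gradient bound, this shows that $v_j-\int\zeta v_j(\cdot,0)$ is locally bounded.

Pass to a subsequence along which $n_j\to N$ locally uniformly and the normalized $v_j$ converge weakly-$*$ locally to $W$. The weak formulations pass to the limit and give

$$N_t=\Delta N-\sigma\nabla\cdot(N\nabla W),\qquad \tau W_t=\Delta W+N\qquad\text{in }\mathbb H\times(-\infty,0),$$

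with no-flux conditions. If $\mathbb H$ is a half-plane, reflect both functions evenly. In either case we obtain a solution on $\mathbb R^2$ with

$$0\le N\le4,\qquad N(0,0)=1,\qquad \int N(t)\le2m .$$

*Conclusion.* If $\sigma=0$, then $N$ is a bounded solution of the heat equation. Thus $N(0,0)\le Cm/s$ for every $s>0$, a contradiction.

Let $\sigma>0$. The field $\nabla W$ is bounded and lies in $L^\infty_t(L^4+L^{4/3})$, so it lies in $L^\infty_tL^4_x$. The field $E[N]$ is also bounded and lies in $L^\infty_tL^4_x$. Both solve $\tau Y_t=\Delta Y+\nabla N$. Their difference is a bounded ancient solution of the heat equation, hence constant, hence zero.

Thus $\sigma N$ satisfies the hypotheses of Lemma 3, because $2\sigma m<8\pi$. This contradicts $N(0,0)=1$. ∎

*Proof of Proposition 2.* Fix $(x,t)$ with $t>0$. The function $s\mapsto V_s(x,t)$ is continuous and equals $v(x,t)$ at $s=t$. At $s=(t-1)_+$ it is at most a constant $C_3$, by (H), (2.2) and (2.3).

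If $t-s=4R^2\le1$, then (2.5) shows that the oscillation of $V_s$ on $Q_R(x,t)$ is at most a constant $C_4$. Here we use that intrinsic and Euclidean distances in $\overline\Omega$ are comparable.

Put $K_1=\max\{C_3,K_0+C_4\}$, and suppose that $v(x,t)>K_1$. Choose $s=t-4R^2\in[(t-1)_+,t)$ with $V_s(x,t)=K_1$. Since $f=n\ge0$,

$$v\ge V_s\ge K_0\qquad\text{on }Q_R(x,t).$$

Lemma 4, applied with radius $R/2$ at each point of $Q_{R/2}(x,t)$, gives $n\le4C_0R^{-2}$ on $Q_{R/2}(x,t)$. Now (4.1), with radius $R/2$, yields

$$v(x,t)\le K_1+C(C_0+m).\qquad∎$$

## 5. Proof of the theorems

Both signal equations have the form

$$\tau(c_t+u\cdot\nabla c)=\Delta c-c+f,$$

with $f=n$ for production and $f=c-nc$ for consumption.

We first assume that $S$ is scalar near $\partial\Omega$, so that the boundary conditions reduce to $\partial_\nu n=\partial_\nu c=0$. The standard contraction argument (see [3, Lemma 2.1] and [5]) gives a unique maximal classical solution on $[0,T_*)$ with $c\in L^\infty_{\rm loc}([0,T_*);W^{1,4})$. It has $n,c\ge0$, and

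$$T_*<\infty\quad\Longrightarrow\quad\sup_{t<T_*}\big(\|n\|_\infty+\|c\|_{W^{1,4}}+\|A^\alpha u\|_2\big)=\infty .\tag{5.1}$$

By comparison, $c\ge e^{-t/\tau}\inf c_0$ for production, and $c\le\|c_0\|_\infty$ for consumption. In both cases $\int n=m$, $\|c\|_1\le C$ and $|f|\le C(1+n)$.

The next three lemmas use nothing else about $n$. Their constants are independent of $S$ and $T_*$. For fluid estimates related to the first one, see [7].

**Lemma 5.** $\sup_t\|u(t)\|_6\le C$.

*Proof.* Let $\mathcal P$ be the Helmholtz projection. The usual smoothing estimates for the Stokes semigroup and duality give, for $1<q<\infty$,

$$\|e^{-tA}\mathcal PF\|_q+t^{1/2}\|\nabla e^{-tA}\mathcal PF\|_q\le C_qt^{-1+1/q}\|F\|_1 .$$

For $k\ge1$, define

$$U(t)=\int_0^te^{-(t-s)(A+k)}\mathcal P(n\nabla\Phi)(s)\,ds .$$

Then $\|U\|_4\le Ck^{-1/4}$ and $\|U\|_{15}+\|\nabla U\|_{5/3}\le C$. The difference $w=u-U$ solves

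$$w_t+Aw=-\kappa\mathcal P(u\cdot\nabla u)+kU.$$

Since $\int(u\cdot\nabla u)\cdot w=-\int(u\cdot\nabla w)\cdot U$ and $\|w\|_4\le C\|\nabla w\|_2$, testing with $w$ gives

$$\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le C\|U\|_4\|\nabla w\|_2^2+\big(\|U\|_4^2+Ck\|U\|_4\big)\|\nabla w\|_2 .$$

Fix $k$ so large that the first term on the right can be absorbed. By Poincaré's inequality, $\|w\|_2$ is bounded. Consequently the integral of $\|\nabla w\|_2^2$ over any time interval of length at most one is bounded.

Put $Y=1+\|A^{1/3}w\|_2^2$. We use the embeddings $D(A^{1/6})\subset L^3$ and $D(A^{1/3})\subset L^6$. Testing with $A^{2/3}w$ gives

$$
\begin{aligned}
Y'&\le C+C\|u\cdot\nabla u\|_{3/2}^2\\
&\le C+C\big(\|u\|_6\|\nabla w\|_2+\|u\|_{15}\|\nabla U\|_{5/3}\big)^2\le C(1+\|\nabla w\|_2^2)Y .
\end{aligned}
$$

Also $Y\le C(1+\|\nabla w\|_2^2)$. The uniform Gronwall lemma bounds $Y$, and hence $\|u\|_6$. ∎

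**Lemma 6.** *Let $v$ solve $\tau v_t=\Delta v-v+f$ with $\partial_\nu v=0$ and $v(0)=c_0$. Then $y=c-v$ satisfies $\sup_t\|y(t)\|_{W^{1,4}}\le C$. In particular, $|y|\le C_5$ for a constant $C_5$.*

*Proof.* For every $k\ge1$,

$$y(t)=\int_0^te^{(t-s)(\mathcal L-k)}\big(ky-u\cdot\nabla v-u\cdot\nabla y\big)(s)\,ds .$$

Lemma 5 and (2.3) give

$$\|u\cdot\nabla v\|_{7/5}\le\|u\|_6\|\nabla v\|_{42/23}\le C,\qquad \|u\cdot\nabla y\|_{7/5}\le C\|\nabla y\|_4 .$$

By (2.2), $\|e^{t\mathcal L}\|_{L^{7/5}\to W^{1,4}}\le Ct^{-27/28}$. So for $T<T_*$, the finite number $Z=\sup_{t\le T}\|y\|_{W^{1,4}}$ satisfies

$$Z\le Ck^{-1/28}\Big(k\sup_{t\le T}\|y\|_{7/5}+1+Z\Big).$$

First fix $k$ large enough to absorb the last term. Then use $\|y\|_{7/5}\le\delta\|y\|_{W^{1,4}}+C_\delta\|y\|_1$ with $\delta$ small, together with $\|y\|_1\le\|c\|_1+\|v\|_1\le C$. ∎

**Lemma 7.** *In the production case, $c\ge c_*$ for a constant $c_*>0$.*

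*Proof.* Integrating the equation gives $\int c\ge\min\{m,\int c_0\}$. The function $Y=\int_\Omega\log c$ satisfies

$$\tau Y'\ge\|\nabla\log c\|_2^2-|\Omega| .$$

The Trudinger–Moser inequality gives

$$\log\int_\Omega c\le C\|\nabla\log c\|_2^2+\frac{Y}{|\Omega|}+C .$$

Hence $Y'\ge-C_6Y-C_7$ with positive constants, and $Y$ is bounded below. Since $\int c\le C$, the function $\ell=-\log c$ satisfies $\|\ell_+(t)\|_1\le C$. It also satisfies

$$\tau(\ell_t+u\cdot\nabla\ell)\le\Delta\ell+1 .$$

Over a unit time interval, the Neumann solution operator of $\tau(\phi_t+u\cdot\nabla\phi)=\Delta\phi$ maps $L^1$ to $L^\infty$ with norm bounded independently of $u$. This is Nash's argument: the transport term drops out of the $L^1$ and $L^2$ estimates, for both the equation and its adjoint.

By comparison, $\ell(t)\le C\|\ell_+(t-1)\|_1+1/\tau\le C$ for $t\ge1$. For $t\le1$, use $c\ge e^{-1/\tau}\inf c_0$. ∎

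### Sensitivities that are scalar near the boundary

The pair $(n,v)$ solves (2.1) with

$$b=S\nabla v+S\nabla y+u .$$

Along the solution, $|S|\le\sigma+\omega(c_*)$ for production and $|S|\le S_0(\|c_0\|_\infty)$ for consumption. By Lemmas 5 and 6, (H) holds with $a=|S||\nabla y|+|u|$.

For consumption, $v=c-y$ is bounded. For production, Proposition 2 applies with

$$\omega_1(r)=\omega\big(\max\{c_*,\,r-C_5\}\big),$$

and again $v$ is bounded. In both cases Proposition 1 bounds $n$.

It follows that $c=v+y$ is bounded in $W^{1,4}$. The force $n\nabla\Phi$ is bounded, so the classical two-dimensional Navier–Stokes estimates bound $\|A^\alpha u\|_2$, and hence $\|u\|_\infty$. Finally $f-\tau u\cdot\nabla c$ is bounded in $L^4$, which bounds $\|c\|_{W^{1,\infty}}$. By (5.1), $T_*=\infty$.

Taking $\sigma=0$ and $\omega(c)=\chi/c$ proves **Theorem A**.

### General matrix-valued sensitivities

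We use the usual boundary approximation [5, 18]. Let $\zeta_i\in C_c^\infty(\Omega)$ satisfy $0\le\zeta_i\uparrow1$, and put

$$S_i=\sigma\,\mathrm{Id}+\zeta_i\,(S-\sigma\,\mathrm{Id}),$$

with $\sigma=0$ in the consumption case. The $S_i$ satisfy the same structural bounds as $S$. So the corresponding global solutions obey the estimates above uniformly in $i$.

On compact subsets of $\overline\Omega\times(0,\infty)$, the $n_i$ are equi-Hölder and $\nabla n_i$ is bounded in $L^2$. Schauder estimates then bound $c_i$ and $u_i$ in $C^{2+\beta,1+\beta/2}$ there, for some $\beta>0$. A subsequence converges to $(n,c,u)$, where $c$ and $u$ solve their equations classically.

The limit $n$ is a weak solution of $n_t=\nabla\cdot(\nabla n-nb)$ with zero boundary flux, where $b=u+S\nabla c$, and $nb$ is Hölder continuous. The conormal gradient estimate [19] gives $n\in C^{1+\beta,(1+\beta)/2}$ for positive times, after decreasing $\beta$. Then $nb$ has the same regularity, and Schauder theory makes $n$ classical.

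By the uniform bounds and Duhamel's formula, the initial data are attained uniformly in $i$. This proves **Theorems B and C**. ∎

## 6. The Liouville theorem

It remains to prove Lemma 3. Let $\Gamma(x)=-\frac1{2\pi}\log|x|$. We first show that the Keller–Segel dissipation is coercive below mass $8\pi$.

**Lemma 8.** *For $0<M<8\pi$ there is $C_M$ such that, whenever $\psi\in H^1(\mathbb R^2)$, $\rho=\psi^2$ and $\int\rho\le M$,*

$$\|\rho\|_2\le C_M\|J\|_2,\qquad J:=2\nabla\psi-\psi\,(\nabla\Gamma*\rho).$$

*Proof.* Both sides scale in the same way under $\psi\mapsto\lambda\psi(\lambda\,\cdot)$. So we may assume that $\|\rho\|_2=1$ and $\|J\|_2\le1$, and we must bound $\|J\|_2$ from below. Expanding the square and integrating by parts,

$$\|J\|_2^2=4\|\nabla\psi\|_2^2+\int\rho|\nabla\Gamma*\rho|^2-2\|\rho\|_2^2 .$$

Thus $\|\psi\|_{H^1}\le C$. By (2.7), after a translation, $\int_{B_1}\rho\ge\mu$ for some $\mu=\mu(M)>0$.

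For $R\ge1$, let $p(x)=(1+|x|^2/R^2)^{-1}$ and $\xi(x)=p(x)x$. Then $|\xi|\le R/2$ and $\nabla\cdot\xi=2p^2$. From the identity $\big|x|y|^2-y|x|^2\big|=|x||y||x-y|$ we get

$$|\xi(x)-\xi(y)|\le p(x)p(y)\Big(1+\frac{|x||y|}{R^2}\Big)|x-y| .$$

Put $q(R)=\int\rho\,p\,|x|/R$. Symmetrizing the double integral and using $(\int\rho p)^2\le M\int\rho p^2$, we find

$$
\begin{aligned}
-\int\psi J\cdot\xi
&=2\int\rho p^2-\frac1{4\pi}\iint\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}\rho(x)\rho(y)\\
&\ge\Big(2-\frac M{4\pi}\Big)\int\rho p^2-\frac{q(R)^2}{4\pi}
\ \ge\ \Big(2-\frac M{4\pi}\Big)\frac\mu4-\frac{q(R)^2}{4\pi}.
\end{aligned}
$$

By Fubini's theorem, $\int_1^\infty q(R)\,dR/R\le\pi M/2$. So for any $R_0>1$ there is $R\in[1,R_0]$ with $q(R)\le\pi M/(2\log R_0)$. Choose $R_0=R_0(M)$ so large that the last expression is at least $(2-\frac M{4\pi})\frac\mu8$. The left side is at most $\frac12R_0\sqrt M\,\|J\|_2$, which proves the lemma. ∎

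*Proof of Lemma 3.* The field $E[N]$ is bounded. The usual bootstrap in Duhamel's formula shows that $N$ is smooth, with all derivatives bounded in $L^1\cap L^\infty$ uniformly in time. This justifies the computations below. The mass $M=\int N<8\pi$ is constant. Suppose that $M>0$.

In this proof, constants $C$ depend only on $M$ and $\tau$. Define

$$z(t)=\int_0^\infty e^{-s}e^{s\Delta}N(t-\tau s)\,ds,\qquad B=E[N]-\nabla z .$$

Then $\tau z_t=\Delta z-z+N$, and the heat kernel estimates give

$$\|z\|_2+\|z\|_4\le C,\qquad \|B\|_\infty\le CM\int_0^\infty(1-e^{-s})s^{-3/2}\,ds\le C .$$

We use the modified entropy $\eta(N)=(1+N)\log(1+N)-N$; compare [20]. Set $X=\nabla(\log(1+N)-z)$ and

$$\mathcal F=\int\Big(\eta(N)-Nz+\tfrac12|\nabla z|^2+\tfrac12z^2\Big),\qquad \mathcal D=\tau\|z_t\|_2^2+\int(1+N)|X|^2 .$$

Since $\nabla N-N\nabla z=(1+N)X+\nabla z$,

$$\mathcal F'=-\mathcal D-\int X\cdot\nabla z+\int NB\cdot X\le-\tfrac12\mathcal D+\tfrac12\|\nabla z\|_2^2+C.\tag{6.1}$$

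Testing the equation for $z$ with $z$ gives

$$\|\nabla z\|_2^2\le\|N\|_{4/3}\|z\|_4+\tau\|z_t\|_2\|z\|_2\le C\|N\|_2^{1/2}+C\mathcal D^{1/2}.\tag{6.2}$$

*The dissipation controls the density.* Let $\psi=\sqrt{1+N}-1$ and $\rho=\psi^2$. Then $N=\rho+2\psi$, $\int\rho\le M$, and

$$2\nabla\psi-\psi\nabla z=\sqrt{1+N}\,X+\nabla z,\qquad (1-\Delta)z=\rho+2\psi-\tau z_t .$$

Let $\Gamma_1$ be the kernel of $(1-\Delta)^{-1}$. The difference $\nabla\Gamma_1-\nabla\Gamma$ is bounded, and $\nabla(1-\Delta)^{-1}$ maps $L^2$ to $L^4$. Hence

$$\nabla z=\nabla\Gamma*\rho+Z_1+Z_2,\qquad \|Z_1\|_\infty\le C,\quad \|Z_2\|_4\le C(1+\mathcal D)^{1/2}.$$

Lemma 8 now gives

$$\|N\|_2\le C+\|\rho\|_2\le C\Big(1+\mathcal D^{1/2}+\|\nabla z\|_2+\|N\|_2^{1/2}(1+\mathcal D)^{1/2}\Big).$$

By (6.2) and Young's inequality, $\|N\|_2\le C(1+\mathcal D)$.

*A universal energy bound.* We have $\int\eta(N)\le C\int N^{5/4}\le C\|N\|_2^{1/2}$. Together with (6.2), this shows that both $\|\nabla z\|_2^2$ and $\mathcal F$ are at most $C(1+\mathcal D)^{1/2}$. Thus (6.1) becomes

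$$\mathcal F'\le C-\tfrac14\mathcal D\le C-C^{-1}\mathcal F_+^2 .$$

Comparison with the Riccati equation on $[-1,0]$ gives $\mathcal F(0)\le C$, whatever the value of $\mathcal F(-1)$. Minimizing $\mathcal F$ over $z$, we deduce that at $t=0$,

$$\int\eta(N)-\frac12\iint\Gamma_1(x-y)N(x)N(y)\le C(M,\tau).\tag{6.3}$$

*Scaling.* The functions $N^\lambda(x,t)=\lambda^2N(\lambda x,\lambda^2t)$ satisfy the same hypotheses with the same mass. So (6.3) holds for all of them. By Fatou's lemma,

$$\int\eta(N^\lambda)\ge(2M-o(1))\log\lambda\qquad(\lambda\to\infty).$$

Since $\Gamma_1(x)\le\frac1{2\pi}\log_+\frac1{|x|}+C$ and $N$ is bounded,

$$\frac12\iint\Gamma_1(x-y)N^\lambda(x)N^\lambda(y)\le\frac{M^2}{4\pi}\log\lambda+O(1).$$

As $2M>M^2/(4\pi)$, these estimates contradict (6.3) for large $\lambda$. Hence $M=0$. ∎
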